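\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\su}{\mathsf u}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Mott's Law for Random Band Matrices with General Variance Profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

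\begin{abstract}
We determine the low-frequency conductivity of random band matrices on $\Z^d$ in the localized phase. In one dimension, we allow any fixed band width and any variance profile with a core and couplings between adjacent blocks. At every energy, the conductivity averaged over the frequencies $[0,\nu]$ is asymptotic to $\frac\pi6\rho^2\xi^3\nu^2\log^2(1/\nu)$, where $\rho$ is the density of states and $\xi$ is the localization length. In every dimension, and wherever fractional moments of the resolvent decay exponentially, we prove Mott's law $\nu^2\log^{d+1}(1/\nu)$ with its exact constant for almost all frequency bands on the logarithmic scale. This result also covers the Anderson model, for which Klein, Lenoble and M\"uller obtained an upper bound with exponent $d+2$. Along the way, we show that the Green's function has an exact exponential decay rate, given by a deterministic norm, and we identify the leading correction to Poisson eigenvalue statistics in every dimension.
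\end{abstract}

\maketitle

\section{Introduction}

Anderson's theory of disordered media \cite{And} distinguishes metals from insulators by the way they conduct. Random band matrices (RBMs) are a standard model for this distinction, and their phase diagram has become much clearer in recent years. In one dimension, Yau and Yin \cite{YY} proved delocalization when the band width $W$ exceeds the square root of the system size by a small power, and Drogin \cite{Dro} proved localization on the scale $W^2$. Poisson statistics and the critical crossover were then obtained in \cite{FZ} and \cite{GR}, and the localization scale of the block Anderson model in \cite{Yin}. Delocalization in higher dimensions was established in \cite{DYYY2,DYYY3,LY}. General variance profiles were treated by Erd\H os and Riabov \cite{ER} and by Fan, Yang and Yin \cite{FYY}, whose model is our starting point. For the Anderson model, the preprints \cite{OAI} present proofs of pure point spectrum in dimension two and of absolutely continuous spectrum at weak disorder in dimensions $d\ge3$.

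The quantum diffusion estimates of \cite{YY,FYY} describe transport down to the frequency at which localization sets in. Below that frequency, a different law is expected. Mott \cite{Mott} argued that an Anderson insulator absorbs at a small frequency $\nu$ through rare pairs of resonant states at distance of order $\log(1/\nu)$, and predicted the conductivity
\begin{equation}\label{eq:mott}
\sigma(\nu)\sim \mathrm{const}\cdot\nu^2\log^{d+1}(1/\nu).
\end{equation}
Berezinskii \cite{Ber} derived \eqref{eq:mott} diagrammatically for a weakly disordered chain. Further derivations at a physical level of rigor appear in \cite{SI,KLP,ISOF}. The main rigorous result is due to Klein, Lenoble and M\"uller \cite{KLM}. For the Anderson model, they bounded the conductivity averaged over $[0,\nu]$ from above by $C\nu^2\log^{d+2}(1/\nu)$. To our knowledge, neither the exponent $d+1$ nor a lower bound of the predicted order has been proved for a finite-range model with independent entries, even in one dimension.

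The goal of this paper is to prove \eqref{eq:mott} and to identify its constant, at fixed band width and fixed disorder. In one dimension, we obtain the asymptotics as $\nu\to0$ without any restriction on $\nu$. In higher dimensions, our result requires an average over a frequency band and allows a sparse set of exceptional bands.

\subsection{The model}

Fix $d,W\ge1$ and divide $\Z^d$ into the blocks $[a]=Wa+\{0,\dots,W-1\}^d$, $a\in\Z^d$.

\begin{definition}[Random band matrix]\label{def:model}
Let $H=(H_{xy})_{x,y\in\Z^d}$ be a real symmetric or complex Hermitian matrix whose entries are independent up to symmetry. We assume the following.
\begin{enumerate}
\item (Block translation invariance) The law of $H$ is invariant under translations by $W\Z^d$.
\item (Finite range) For some $R_0$, we have $H_{xy}=0$ whenever $|x-y|>R_0$. All moments of the entries are finite.
\item (Regular diagonal) Each $V_x:=H_{xx}$ has a bounded density $f_x$ that is Lipschitz on each of finitely many intervals partitioning $\R$.
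\item (Irreducibility) For some $c>0$, the pairs $x\ne y$ with $\E|H_{xy}|^{-c}<\infty$ form a connected graph on $\Z^d$.
\end{enumerate}
\end{definition}

Almost surely, the entries grow more slowly than any power of the distance to the origin. Hence $H$ and its restrictions $H_\Lambda$ to subsets $\Lambda\subset\Z^d$ are essentially self-adjoint on finitely supported vectors. For finite $\Lambda$, write $G^\Lambda=(H_\Lambda-E)^{-1}$.

\begin{definition}[Localized interval]\label{def:loc}
A bounded open interval $I$ is \emph{localized} if there are $s\in(0,1)$ and $C,c>0$ such that
\begin{equation}\label{eq:FM}
\E|G^\Lambda(x,y)|^s\le Ce^{-c|x-y|}
\end{equation}
for all $E\in I$, all cubes $\Lambda$ made of blocks, and all $x,y\in\Lambda$.
\end{definition}

This is the usual output of the fractional moment method. It holds in every dimension for the Anderson model at strong disorder \cite{AM} and for the Wegner orbital model at weak coupling \cite{PSSS}. In one dimension we will prove it under the following version of the core condition of \cite{FYY}.

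\begin{definition}[Chain with a core]\label{def:core}
We call $H$ a \emph{chain with a core} if $d=1$, only equal or adjacent blocks are coupled, and each diagonal block has a continuous and strictly positive density on the real symmetric matrices (if $H$ is real) or on the Hermitian matrices (if $H$ is complex).
\end{definition}

\begin{example}[Gaussian band matrices]
Let the entries be centered Gaussians whose variance profile $S$ is block translation invariant, has finite range, is positive on the diagonal blocks, and connects $\Z^d$. This is the infinite-volume version of the model in \cite{FYY}, and it satisfies Definition \ref{def:model}. In one dimension it is a chain with a core whenever $S$ is block tridiagonal. This includes the model of \cite{YY}, Wegner orbital models with arbitrary profiles in the hopping blocks, and profiles with $S_{xy}>0$ exactly when $|x-y|\le W$.
\end{example}

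\begin{example}[Anderson models]
Definition \ref{def:model} allows deterministic hopping. It covers the Anderson model with uniform or Gaussian potential, and the block Anderson model. In one dimension, the Gaussian Anderson model and the block Anderson model are chains with a core.
\end{example}

\subsection{Main results}

Let $I$ be localized and $E\in I$. We will see that the spectrum in $I$ is almost surely simple and pure point, with exponentially decaying normalized eigenfunctions $\psi_j$ and eigenvalues $E_j$. The Green's function $G=(H-E)^{-1}$ has well-defined entries, and the density of states per site, $\rho=\rho(E)$, is continuous on $I$. Write $\Av_x:=W^{-d}\sum_{x\in[0]}$. Our first result gives a precise meaning to the localization length.

\begin{theorem}[Localization length]\label{thm:norm}
Let $E$ belong to a localized interval. There is a deterministic norm $\gamma=\gamma_E$ on $\R^d$ such that
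\[
\E\big|\log|G(x,y)|+\gamma(y-x)\big|=o(|x-y|)\qquad\text{as }|x-y|\to\infty .
\]
\end{theorem}

Let $\mathcal B=\{v\in\R^d:\gamma(v)\le1\}$. For $d=1$, write $\mathcal B=[-\xi,\xi]$. As in \cite{KLM}, we study the zero-temperature Kubo conductivity at Fermi energy $E$, averaged over the frequencies in $[0,\nu]$:
\begin{equation}\label{eq:kubo}
\bar\sigma(\nu):=\frac\pi\nu\Av_x\E\sum_{E_k\le E<E_j\le E_k+\nu}(E_j-E_k)\,|\langle\psi_j,X\psi_k\rangle|^2\,|\psi_j(x)|^2 .
\end{equation}
Here $X$ is multiplication by the first coordinate, and the factor $|\psi_j(x)|^2$ turns the sum into a trace per site.

\begin{theorem}[Mott's law in one dimension]\label{thm:1d}
For a chain with a core, every bounded open interval is localized. For every $E\in\R$, we have $\rho>0$ and
\[
\lim_{\nu\downarrow0}\frac{\bar\sigma(\nu)}{\nu^2\log^2(1/\nu)}=\frac\pi6\,\rho^2\xi^3 .
\]
\end{theorem}

To state the result in general dimension, set
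\[
\cR(T):=\frac{\bar\sigma(\nu)}{\nu^2\log^{d+1}(1/\nu)}\bigg|_{\nu=e^{-T}},\qquad
\mathfrak m:=\frac{\pi(d+2)}{12}\,\rho^2\int_{\mathcal B}v_1^2\dd v .
\]
Fix $T_0$ large enough that $\cR$ is defined on $[T_0,\infty)$.

\begin{theorem}[Mott's law in every dimension]\label{thm:alld}
Let $H$ be as in Definition \ref{def:model} and let $E$ belong to a localized interval. Then
\begin{equation}\label{eq:band}
\lim_{\ell\to\infty}\limsup_{T\to\infty}\frac1T\int_{T_0}^T\bigg|\frac1\ell\int_s^{s+\ell}\cR(s')\dd s'-\mathfrak m\bigg|\dd s=0 .
\end{equation}
In particular, $T^{-1}\int_{T_0}^T\cR\to\mathfrak m$. If $\rho>0$, then for each $\e>0$ there is $C_\e$ such that
\begin{equation}\label{eq:twosided}
C_\e^{-1}\nu^2\log^{d+1}(1/\nu)\le\bar\sigma(\nu)\le C_\e\nu^2\log^{d+1}(1/\nu)
\end{equation}
whenever $\log(1/\nu)$ lies outside a set of upper density at most $\e$.
\end{theorem}

The same resonant pairs govern the residual level repulsion. Let $P_J$ be the spectral projection of $H$ onto $J=[E-\nu,E+\nu]$, and define
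\begin{equation}\label{eq:N}
N_{xy}:=P_J(x,x)P_J(y,y)-|P_J(x,y)|^2,\qquad
\mathcal C(\nu):=\Av_x\sum_y\big(\E N_{xy}-\E P_J(x,x)\,\E P_J(y,y)\big).
\end{equation}
In a finite volume, the corresponding sum over all $x,y$ is the variance minus the mean of the number of eigenvalues in $J$. Thus $\mathcal C$ measures the deviation from Poisson statistics per site. The next theorem confirms the logarithmic law predicted by Sivan and Imry \cite{SI}. It involves no average over $\nu$.

\begin{theorem}[Level repulsion]\label{thm:rep}
In the setting of Theorem \ref{thm:alld},
\[
\lim_{\nu\downarrow0}\frac{\mathcal C(\nu)}{(2\nu)^2\log^d(1/\nu)}=-\rho^2\,\mathrm{vol}(\mathcal B).
\]
\end{theorem}

\subsection{Key ideas}

The physical picture is Mott's. The use of Minami's estimate to count pairs of levels is taken from \cite{KLM}. That count allows all pairs within distance $CT$, where $T=\log(1/\nu)$, and gives each a dipole moment of order $T$. This produces $T^{d+2}$. To find the true order, one has to know which pairs are hybridized.

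We first assign each pair of eigenfunctions to pairs of sites, using the squared $2\times2$ minors of the eigenfunctions as weights. For given sites $x,y$, we condition on everything except $V_x$ and $V_y$. The Schur complement reduces the problem to a $2\times2$ matrix, as in the theory of resonant delocalization \cite{AW13}. Up to a negligible error, its off-diagonal entry has modulus $e^{-\tau(x,y)}$, where
\begin{equation}\label{eq:tau}
\tau(x,y):=-\log\frac{|G(x,y)|}{\|G\delta_x\|\,\|G\delta_y\|}.
\end{equation}
The integral over $V_x,V_y$ is then explicit, because its Jacobian cancels the minor. Only pairs with $\tau(x,y)=T+O(1)$ contribute.

The second observation is that $\tau$ obeys the triangle inequality up to an error with exponential tails. Inside the spectrum there is no positivity to prevent cancellations between paths, but the randomness of one intermediate diagonal entry makes them unlikely. Subadditivity then gives Theorem \ref{thm:norm}. For nonnegative potentials and energies below the spectrum, such a norm was constructed by Zerner \cite{Zer}.

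It remains to count the sites in a shell of unit thickness for this random distance. In one dimension, the core gives exact regeneration times, and the renewal theorem applies. In higher dimensions, the triangle inequality must be nearly saturated along rays, which determines the count for most shells. We do not prove that $\cR(T)$ itself converges when $d\ge2$. The same obstacle appears in first-passage percolation, where the boundary of the ball is shown in \cite{DHL} to have the expected size for most radii. We also make no claim of uniformity in $W$.

\subsection*{Organization of the remaining text}
Section \ref{sec:pre} collects the basic resolvent estimates. Section \ref{sec:norm} proves Theorem \ref{thm:norm}. Section \ref{sec:two} carries out the two-level reduction. Theorems \ref{thm:alld} and \ref{thm:rep} are proved in Section \ref{sec:count}, and Theorem \ref{thm:1d} in Section \ref{sec:1d}. The appendix contains a decorrelation estimate.

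\subsection*{Notations}
Constants $C,c>0$ may depend on the model and on $I,E$, and may change from line to line. On $\Z^d$ and $\R^d$, $|\cdot|$ is the $\ell^1$ norm. For vectors in $\ell^2$, $\|\cdot\|$ is the Hilbert norm. A family of nonnegative random variables $\zeta$ is \emph{tame} if $\sup\E\zeta^c<\infty$ for some $c>0$. We write $a\preceq b$ if $a\le\zeta b$ for a tame family $\zeta$. Tameness is preserved by sums and products of boundedly many terms, and by series whose deterministic coefficients decay faster than a sufficiently high power. A quantity is \emph{negligible} if it is $O(T^{-D})$ for every $D$.

\section{Preliminaries}\label{sec:pre}

Until Section \ref{sec:1d}, we fix a localized interval $I$ and $E\in I$. We use two standard forms of the Wegner estimate \cite[Chapter 4]{AW}. The expected spectral measure of $\delta_x$, for $H$ or any restriction, has density at most $\|f_x\|_\infty$. In particular, $E$ is almost surely not an eigenvalue. Also, for a finite set $F$, $V_F:=\diag(V_x)_{x\in F}$, and any deterministic Hermitian $K$,
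\begin{equation}\label{eq:wegner}
\P\big(\|(V_F-K)^{-1}\|>u\big)\le C|F|/u .
\end{equation}

\subsection{Green's function and Schur complements}

The passage from fractional moments to eigenfunction correlators \cite[Chapter 7]{AW} shows that \eqref{eq:FM} implies pure point spectrum in $I$ and, for some $\mu>0$,
\begin{equation}\label{eq:Q}
\E Q(x,y)\le Ce^{-\mu|x-y|},\qquad Q(x,y):=\sum_{\lambda\in I}|P_{\{\lambda\}}(x,y)|\le1 .
\end{equation}

Apply Fatou's lemma to $\sum_ye^{c|x-y|/2}|G^\Lambda(y,x)|^s$ as $\Lambda\uparrow\Z^d$, and pass to a pointwise convergent subsequence along which the lower limit is attained. This gives an $\ell^2$ solution $g_x=G(\cdot,x)$ of $(H-E)g_x=\delta_x$. It is unique since $E$ is not an eigenvalue, and $G$ is Hermitian since $H$ is self-adjoint. Moreover,
\begin{equation}\label{eq:G}
|G(x,y)|\preceq e^{-c|x-y|},\qquad \|g_x\|+\|g_x\|^{-1}\preceq1 ,
\end{equation}
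where the last bound uses $1=\langle(H-E)\delta_x,g_x\rangle$.

\begin{lemma}[Schur complements]\label{lem:schur}
Let $F\subset\Z^d$ have bounded cardinality. Almost surely, $G_F=(G(a,b))_{a,b\in F}$ is invertible. Define
\[
A:=G_F^{-1},\qquad K:=V_F-A,\qquad u_a:=\sum_{b\in F}g_bA_{ba},\qquad R:=G-G(\cdot,F)\,A\,G(F,\cdot).
\]
Then $K$, $u_a$ and $R$ do not depend on $V_F$, and $\|A\|$, $|A_{aa}|^{-1}$ and $\|R\delta_z\|$ are tame. If $F=\{x,y\}$, then
\begin{equation}\label{eq:udecay}
|A_{xy}|\preceq e^{-c|x-y|},\qquad |u_a(z)|\preceq e^{-c|z-a|}.
\end{equation}
\end{lemma}

\begin{proof}
If $G_F\alpha=0$ with $\alpha\neq0$, then $\sum_a\alpha_ag_a$ is an eigenfunction of $H_{F^c}$ at $E$. This has probability zero. For the same reason, $u_a$ is the unique $\ell^2$ vector that equals $\delta_a$ on $F$ and solves $(H-E)u_a=0$ off $F$. Similarly, $R$ is the Green's function of $H_{F^c}$, extended by zero. Neither depends on $V_F$. Let $F'$ consist of the sites outside $F$ within distance $R_0$ of $F$. Since $(H-E)u_a=\sum_b\delta_bA_{ba}$, we have
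\begin{equation}\label{eq:schur}
u_a=\delta_a-\sum_{z\in F'}R\delta_z\,H_{za},\qquad A=H_F-E-H_{FF'}R_{F'}H_{F'F}.
\end{equation}
Thus $K$ does not depend on $V_F$. The matrix $R_{F'}$ is the inverse of the $F'\times F'$ block of $G_{F\cup F'}^{-1}$, so it is tame by \eqref{eq:wegner}. Hence $\|A\|$ is tame, and so is $\|R\delta_z\|$ by \eqref{eq:G}. The bound on $|A_{aa}|^{-1}$ is again \eqref{eq:wegner}. Finally, $|A_{xy}|=|G(x,y)\det A|$ when $F=\{x,y\}$, which gives \eqref{eq:udecay}.
\end{proof}

\subsection{Minami's estimate}

For every complex $2\times2$ matrix $M$ with $\im M>0$, one has
\[
\int_{\R^2}\det\im(\diag(v)-M)^{-1}\dd v\le\pi^2;
\]
see \cite{Min}, and \cite{GV} for nonsymmetric $M$. For $x\ne y$, the restriction of $(H-E-\mathrm i\nu)^{-1}$ to $\{x,y\}$ has this form with $v=(V_x,V_y)$. Since $P_J\le2\nu\im(H-E-\mathrm i\nu)^{-1}$, the quantity in \eqref{eq:N} satisfies
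\begin{equation}\label{eq:minami}
\E_{xy}N_{xy}\le C\nu^2 ,
\end{equation}
where $\E_{xy}$ averages only over $V_x$ and $V_y$.

Covering $I$ by $O(1/\nu)$ intervals and letting $\nu\to0$, we see that all $2\times2$ principal minors of all eigenprojections vanish. The spectrum in $I$ is therefore simple, as in \cite{KM}. Define
\[
D_{jk}(x,y):=|\psi_j(x)\psi_k(y)-\psi_j(y)\psi_k(x)|^2 .
\]
Orthonormality and the Cauchy--Binet formula give
\begin{equation}\label{eq:minor}
\sum_yD_{jk}(x,y)=|\psi_j(x)|^2+|\psi_k(x)|^2\quad(j\ne k),\qquad N_{xy}=\sum_{E_k<E_j\text{ in }J}D_{jk}(x,y).
\end{equation}

\section{The localization length}\label{sec:norm}

\begin{lemma}[Triangle inequality]\label{lem:triangle}
Uniformly in $x,y,z\in\Z^d$, we have $|G(x,y)G(y,z)|\preceq|G(x,z)|$.
\end{lemma}

\begin{proof}
If $y\in\{x,z\}$, use \eqref{eq:G}. Otherwise apply Lemma \ref{lem:schur} with $F=\{y\}$, so that $A=V_y-K$ is a scalar and $g_y=u_y/A$. We may assume $u_y(x)u_y(z)\ne0$. Then
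\[
G(x,z)=G(x,y)G(y,z)\,A\,(1+\beta A),\qquad \beta:=\frac{R(x,z)}{u_y(x)\overline{u_y(z)}},
\]
and $\beta$ does not depend on $V_y$. Suppose $|1+\beta A|\le\e\le1/2$ and $|A|\le M$. Then $|\beta|\ge1/(2M)$, so $V_y$ is confined to an interval of length $4\e M$. Hence
\[
\P(|1+\beta A|\le\e)\le C\e M+CM^{-c}.
\]
Taking $M=\e^{-1/2}$ shows that $|1+\beta A|^{-1}$ is tame. So is $|A|^{-1}$.
\end{proof}

\begin{lemma}[Lower bound at short distances]\label{lem:lower}
If $|x-y|$ is bounded, then $|G(x,y)|^{-1}\preceq1$.
\end{lemma}

\begin{proof}
The case $x=y$ is in Lemma \ref{lem:schur}. By irreducibility and Lemma \ref{lem:triangle}, it suffices to treat $x\ne y$ with $|H_{xy}|^{-1}\preceq1$. Put $M=H-E$, and let $\mathcal N$ be the set of sites within distance $R_0$ of $x$ or $y$. Consider a partition $\mathcal N=\mathcal N_1\sqcup\mathcal N_2$ with $x\in\mathcal N_1$ and $y\in\mathcal N_2$, and set
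\[
s_{ij}=\sum_{a\in\mathcal N_i,\,b\in\mathcal N_j}M_{xa}G(a,b)M_{by}.
\]
The identities $GM=MG=1$ give $s_{11}+s_{12}=0$ and $s_{11}+s_{21}=H_{xy}$. Thus $H_{xy}=s_{21}-s_{12}$. It follows that some entry of $G$ crossing the partition has modulus at least
\[
q:=\min\Big\{1,\ |H_{xy}|\Big/\Big(\sum_a|M_{xa}|\sum_b|M_{by}|\Big)\Big\}.
\]
Since the partition is arbitrary, a self-avoiding path in $\mathcal N$ joins $x$ to $y$ with $|G|\ge q$ at every step. There are boundedly many possible paths, so Lemma \ref{lem:triangle} gives $q^{|\mathcal N|}\preceq|G(x,y)|$. Finally, $q^{-1}$ is tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
By \eqref{eq:G}, we may work with the symmetric function $\tau$ in \eqref{eq:tau}. The two lemmas give
\begin{equation}\label{eq:sub}
\tau(x,z)\le\tau(x,y)+\tau(y,z)+\zeta_{xyz},\qquad \zeta_{xyz}\ge0,\quad e^{\zeta_{xyz}}\preceq1 ,
\end{equation}
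and, by iteration along lattice paths,
\begin{equation}\label{eq:lip}
\E|\tau(x,y)-\tau(x',y')|\le C(1+|x-x'|+|y-y'|).
\end{equation}
On $W\Z^d$, the function $a(v)=\E\tau(0,v)+C$ is even and subadditive. By \eqref{eq:G} and \eqref{eq:lip}, it lies between $c|v|-C$ and $C|v|+C$. Hence $\gamma(v)=\lim_n a(nv)/n$ exists and extends to a norm.

We finish with the usual almost subadditive argument; compare \cite{Der}. Fix $v\in W\Z^d\setminus\{0\}$ and $k\ge1$. Split $\tau(0,nv)$ into steps $kv$ using \eqref{eq:sub}. Translation by $kv$ is ergodic, so the mean ergodic theorem yields
\[
\limsup_{n\to\infty}\E\big(\tau(0,nv)/n-\gamma(v)\big)_+\le|a(kv)/k-\gamma(v)|+C/k .
\]
The right side tends to zero as $k\to\infty$. Since the means converge, $\tau(0,nv)/n\to\gamma(v)$ in $L^1$. Approximating all directions by finitely many rational ones and using \eqref{eq:lip}, we conclude that
\begin{equation}\label{eq:shape}
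\E|\tau(x,y)-\gamma(y-x)|=o(|x-y|).\qedhere
\end{equation}
\end{proof}

The value of $V_x$ that would make $E$ an eigenvalue, and the density at that value, are
\[
\kappa_x:=V_x-1/G(x,x),\qquad w_x:=f_x(\kappa_x).
\]

\begin{lemma}[Resonant values]\label{lem:dos}
We have $\sup_a\P(|\kappa_x-a|\le\e)\le C\e^c$. The function $\rho_x(E):=\E w_x$ is continuous on $I$ and is the density of the expected spectral measure of $\delta_x$. In particular, $\rho=\Av_x\rho_x$.
\end{lemma}

\begin{proof}
Take $F=\{x,y\}$ with $|x-y|=1$. Then $\kappa_x=K_{xx}+|K_{xy}|^2/A_{yy}$. By Lemma \ref{lem:lower}, $|K_{xy}|=|G(x,y)/\det G_F|$ has a tame inverse. On the event $|K_{xy}|\ge1/M$, the conditions $|A_{yy}|\le M$ and $|\kappa_x-a|\le\e$ confine $V_y$ to a set of measure at most $2\e M^4$. Taking $M=\e^{-1/8}$ proves the first claim.

Write $\langle\delta_x,(H-E-\mathrm i\eta)^{-1}\delta_x\rangle=(V_x-\kappa_x(\eta))^{-1}$. The average of its imaginary part over $V_x$ is $\pi$ times the Poisson integral of $f_x$ at $\kappa_x(\eta)$. As $\eta\downarrow0$, $\kappa_x(\eta)$ tends to $\kappa_x$, which is almost surely a continuity point of $f_x$. This identifies the density. Finally,
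\[
G(x,x;E)-G(x,x;E')=(E-E')\langle g_x(E'),g_x(E)\rangle,
\]
so $\kappa_x$ is continuous in probability as a function of $E$. Hence $\rho_x$ is continuous.
\end{proof}

\section{Two-level reduction}\label{sec:two}

Put $T=\log(1/\nu)$ and $\chi(a,b)=(a-b)\one(b\le0<a\le b+1)$. Fix a large constant $C_1$, and let $X^x$ be multiplication by $(z_1-x_1)\one(|z-x|\le C_1T)$. Define
\[
\chi_{jk}:=\chi\Big(\frac{E_j-E}\nu,\frac{E_k-E}\nu\Big),\qquad
Y_{xy}:=\sum_{j,k}\chi_{jk}\,|\langle\psi_j,X^x\psi_k\rangle|^2D_{jk}(x,y).
\]
Note that $Y_{xy}\le CT^2N_{xy}\le CT^2$. We also need the functions
\[
\Phi(u):=2e^{2u}(1-4e^{2u})_+^{1/2},\qquad
\Psi(u):=\mathrm{area}\Big\{(a,b)\in\R^2:\Big\|\begin{pmatrix}a&e^u\\e^u&b\end{pmatrix}\Big\|\le1\Big\}.
\]
The function $\Phi$ is bounded and H\"older continuous, with $\int\Phi=1/6$. The function $\Psi$ is continuous, vanishes for $u\ge0$, and tends to $4$ as $u\to-\infty$.

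\begin{lemma}[Contribution of two sites]\label{lem:two}
If $0<|x-y|\le\sqrt T$, then $\E Y_{xy}\le CT\nu^2$. Uniformly for $\sqrt T\le|x-y|\le2C_1T$,
\begin{align}
\nu^{-2}\E N_{xy}&=\E\big[w_xw_y\Psi(T-\tau(x,y))\big]+o(1),\label{eq:twoN}\\
\nu^{-2}\E Y_{xy}&=\E\big[r_{xy}^2w_xw_y\Phi(T-\tau(x,y))\big]+\text{a negligible term}.\label{eq:twoY}
\end{align}
Here $r_{xy}$ is a random variable with $|r_{xy}|\le CT$, and $r_{xy}=y_1-x_1+O(T^{1/4})$ if $|x-y|\le C_1T/2$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:schur} with $F=\{x,y\}$. We use three scales,
\[
M=e^{T^{1/4}},\qquad\theta=e^{-T^{1/3}},\qquad\delta=e^{-c\sqrt T},
\]
and absorb powers of $M$ and $T$ into $\delta$ by decreasing $c$.

\medskip\noindent\textbf{Step 1} (Good events).
Let $\cG$ be the event that, for all $a\in F$ and $z\in\Z^d$,
\[
|u_a(z)|\le Me^{-c|z-a|},\qquad\|R\delta_z\|\le M(1+|z-x|)^C .
\]
If $|x-y|\ge\sqrt T$, we also require that $K_{aa}$ be at distance at least $\theta$ from the discontinuities of $f_a$. This event does not depend on $V_x,V_y$. Its complement has negligible probability by Lemmas \ref{lem:schur} and \ref{lem:dos}, since
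\begin{equation}\label{eq:kappa}
|\kappa_x-K_{xx}|=|A_{xy}|^2/|A_{yy}|\preceq e^{-c|x-y|},
\end{equation}
and likewise for $y$. By \eqref{eq:minami}, the contribution of $\cG^c$ to $\nu^{-2}\E N_{xy}$ and $\nu^{-2}\E Y_{xy}$ is negligible.

Let $\cL$ be the event that $Q(a,z)\le\nu^{-10}e^{-\mu|z-a|/2}$ for all $a\in F$ and $z\in\Z^d$. By \eqref{eq:Q}, $\P(\cL^c)\le C\nu^{10}$. In Steps 2 and 3 we work on $\cG\cap\cL$. Call $\psi_j$ \emph{visible} if $\max_{a\in F}|\psi_j(a)|\ge\nu^5$. On $\cL$, a visible eigenfunction satisfies $\sum_z(1+|z-x|)^C|\psi_j(z)|\le T^{C'}$. The others satisfy
\begin{equation}\label{eq:invisible}
\sum_{j\text{ invisible}}|\psi_j(a)|^2=\sum_z\sum_{j\text{ invisible}}|\psi_j(a)|^2|\psi_j(z)|^2\le\sum_z\min\{\nu^{10},Q(a,z)\}\le\nu^9 .
\end{equation}
Pairs containing an invisible eigenfunction thus contribute $O(\nu^8)$ to $N_{xy}$ and $Y_{xy}$.

\medskip\noindent\textbf{Step 2} (Visible eigenfunctions).
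Set $\phi_a=u_a/\|u_a\|$, $U=(\phi_x,\phi_y):\C^2\to\ell^2$, and $Z=\diag(\|u_x\|,\|u_y\|)$. Define
\[
h:=Z^{-1}AZ^{-1}=\begin{pmatrix}\e_x&t\\\bar t&\e_y\end{pmatrix},\qquad
\e_a=\frac{V_a-K_{aa}}{\|u_a\|^2},\qquad t=\frac{-K_{xy}}{\|u_x\|\|u_y\|}.
\]
Let $\psi$ be visible, with eigenvalue $\lambda$ satisfying $|\lambda-E|\le3\nu$, and put $\alpha=Z\psi|_F$. Then
\begin{equation}\label{eq:green}
\psi-U\alpha=(\lambda-E)R\psi,\qquad h\alpha=(\lambda-E)U^*\psi .
\end{equation}
In the first identity, $R\psi=\sum_z\psi(z)R\delta_z$ converges absolutely. Both sides vanish on $F$ and solve the same equation off $F$, so they agree. The second identity follows by pairing $\psi$ with $(H-E)u_a$. In particular, $\|\psi-U\alpha\|\le\nu MT^C\le\nu^{1/2}$.

If $|x-y|\le\sqrt T$, the decay of $u_x,u_y$ now gives $\|X^x\psi\|\le C\sqrt T$. Together with \eqref{eq:minami}, this proves the first assertion of the lemma.

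From now on, $|x-y|\ge\sqrt T$. Then $U^*U=1+O(\delta)$, so \eqref{eq:green} gives
\begin{equation}\label{eq:approx}
h\alpha=(\lambda-E)\alpha+O(\delta\nu).
\end{equation}
The vectors $\alpha$ of distinct visible eigenfunctions are orthonormal up to $O(\delta)$. Therefore at most two visible eigenvalues lie within $3\nu$ of $E$. If two lie in $J$, then $\|h\|\le2\nu$.

\medskip\noindent\textbf{Step 3} (Existence of the two levels).
Suppose $\|h\|\le2\nu$, and let $h\alpha=e\alpha$ with $\|\alpha\|=1$. Put $\phi=U\alpha$ and $\phi'=\phi+eR\phi$. By \eqref{eq:schur},
\[
(H-E-e)\phi'=\begin{cases}eZ(1-U^*U)\alpha&\text{on }F,\\-e^2R\phi&\text{off }F.\end{cases}
\]
This vector has norm $O(\delta\nu)$. Hence $\phi'$ is within $O(\delta^{1/2})$ of its spectral projection onto the interval of radius $\delta^{1/2}\nu$ about $E+e$. On the other hand, $\|\phi'\|\le2$ and $\|\phi'|_F\|\ge c/M$. By \eqref{eq:invisible}, this interval contains a visible eigenvalue.

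Let $e_+\ge e_-$ be the eigenvalues of $h$. Call $h$ \emph{exceptional} if $\|h\|\le2\nu$ and one of the numbers $e_+/\nu$, $e_-/\nu$, $(e_+-e_-)/\nu$ is within $\theta$ of $\{0,\pm1\}$. If $\|h\|\le2\nu$ and $h$ is not exceptional, there are exactly two visible eigenvalues within $3\nu$ of $E$. They equal $E+e_\pm+O(\delta^{1/2}\nu)$. By \eqref{eq:approx}, their vectors $\alpha$ are within $O(\delta/\theta)$ of unit eigenvectors of $h$.

Put $r_{xy}=\langle\phi_y,X^x\phi_y\rangle-\langle\phi_x,X^x\phi_x\rangle$ on $\cG$, and $r_{xy}=y_1-x_1$ elsewhere. The decay of $u_a$ gives the stated bounds on $r_{xy}$, as well as $\langle\phi_x,X^x\phi_y\rangle=O(\delta)$. The matrix element of $\diag(0,r)$ between the two eigenvectors of $h$ has modulus $|rt|/(e_+-e_-)$. Combining Steps 2 and 3, for every nonexceptional $h$ we get
\begin{equation}\label{eq:model}
N_{xy}=\frac{\one(\|h\|\le\nu)}{\|u_x\|^2\|u_y\|^2}+\mathcal E_1,\qquad
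Y_{xy}=\frac{\chi(e_+/\nu,e_-/\nu)}{\|u_x\|^2\|u_y\|^2}\,\frac{r_{xy}^2|t|^2}{(e_+-e_-)^2}+\mathcal E_2,
\end{equation}
with $|\mathcal E_i|\le\theta\,\one(\|h\|\le2\nu)+C\nu^8$.

\medskip\noindent\textbf{Step 4} (Integration).
Condition on everything except $V_x,V_y$, and assume $\cG$. The pair $(\e_x,\e_y)$ has density
\[
\prod_{a\in F}\|u_a\|^2f_a(K_{aa}+\|u_a\|^2\e_a)\le CM^4 .
\]
Use the variables $p=(\e_x+\e_y)/(2\nu)$ and $q=(\e_x-\e_y)/\nu$, so that $\dd\e_x\dd\e_y=\nu^2\dd p\dd q$. With $s=|t|/\nu$ and $\omega=(q^2+4s^2)^{1/2}$, we have $e_\pm/\nu=p\pm\omega/2$.

The image of $\dd p\dd q$ in the variables $(p,\omega)$ has density $2\omega(\omega^2-4s^2)^{-1/2}$ on $\omega>2s$. This density is locally in $L^{3/2}$, uniformly in $s$. Hence $h$ is exceptional with conditional probability at most $CM^4\theta^{1/3}\nu^2$. After division by $\nu^2$, the exceptional event and the errors $\mathcal E_i$ are negligible. So is the error made by replacing $f_a(K_{aa}+\|u_a\|^2\e_a)$ with $f_a(K_{aa})$ on $\{\|h\|\le2\nu\}$.

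The factors $\|u_a\|^2$ in the density cancel those in \eqref{eq:model}. The remaining integral for $N_{xy}$ is $\Psi(\log s)$, and the one for $Y_{xy}$ is
\[
\iint\one(|p|<\omega/2,\ \omega\le1)\,\omega\,\frac{s^2}{\omega^2}\dd p\dd q=2s^2(1-4s^2)_+^{1/2}=\Phi(\log s).
\]
Finally, $u_x=A_{xx}g_x+A_{yx}g_y$ and $|K_{xy}|=|G(x,y)|\,\big|A_{xx}A_{yy}-|A_{xy}|^2\big|$. Lemma \ref{lem:schur} and \eqref{eq:G} therefore give $\log s=T-\tau(x,y)+O(\delta)$ outside an event of negligible probability. Similarly, \eqref{eq:kappa} gives $f_a(K_{aa})=w_a+O(\delta)$. This proves \eqref{eq:twoN} and \eqref{eq:twoY}.
\end{proof}

For a function $g$ on $\Z^d$, define
\[
\mathcal S_g(T):=\Av_x\sum_yg(y-x)\,\E\big[w_xw_y\Phi(T-\tau(x,y))\big].
\]
We have $\Phi(u)\le Ce^{cu}$ for every $c\in(0,2]$. Thus \eqref{eq:G} implies, for $C_1$ large,
\begin{equation}\label{eq:far}
\sum_{|y-x|>C_1T/2}|y-x|^2\,\E\Phi(T-\tau(x,y))\le C\nu .
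\end{equation}

\begin{lemma}[Reduction of the conductivity]\label{lem:reduce}
As $T=\log(1/\nu)\to\infty$,
\[
\nu^{-2}\bar\sigma(\nu)=\frac\pi2\,\mathcal S_{y_1^2}(T)+O(T^{5/4})\,\mathcal S_1(T)+o(T^{d+1}).
\]
\end{lemma}

\begin{proof}
Insert $1=\sum_y|\psi_k(y)|^2$ into \eqref{eq:kubo} and use block translation invariance. This shows that $|\psi_j(x)|^2$ may be replaced by $|\psi_k(x)|^2$. By \eqref{eq:minor} and orthogonality,
\[
\bar\sigma(\nu)=\frac\pi2\Av_x\sum_y\E\sum_{j,k}\chi_{jk}|\langle\psi_j,(X-x_1)\psi_k\rangle|^2D_{jk}(x,y).
\]
If $X-x_1$ is replaced here by $X-x_1-X^x$, Bessel's inequality bounds the sum over $y,j,k$ by $2\sum_{|z-x|>C_1T}|z-x|^2Q(x,z)$. For $C_1$ large, its expectation is $O(\nu^{20})$. Since $\sum_yY_{xy}\le CT^2$, the Cauchy--Schwarz inequality gives
\[
\bar\sigma(\nu)=\frac\pi2\Av_x\sum_y\E Y_{xy}+O(\nu^9).
\]
Bessel's inequality also gives $Y_{xy}\le CT^2\sum_{|z-x|\le C_1T}Q(y,z)$. Hence the sites $|y-x|>2C_1T$ contribute $O(\nu^9)$.

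Apply Lemma \ref{lem:two} and \eqref{eq:far} to the remaining sites. Those with $|y-x|\le\sqrt T$ contribute $O(T^{d/2+5/4})=o(T^{d+1})$ to either side of the claimed formula.
\end{proof}

\section{Counting resonant pairs}\label{sec:count}

\subsection{Equidistribution of the tunneling amplitudes}

Let $k_\ell=\ell^{-1}\one_{[0,\ell)}$. In this subsection, $\delta_a$ denotes the unit mass at $a\in\R$. For a nonnegative, compactly supported Lipschitz function $g$ on $\R^d$, define the measures
\[
m_L:=\Av_x\sum_yg\Big(\frac{y-x}L\Big)\E\big[w_xw_y\delta_{\tau(x,y)}\big],\qquad
m_L^0:=\rho^2\int_{\R^d}g(y/L)\,\delta_{\gamma(y)}\dd y .
\]

\begin{lemma}\label{lem:equi}
We have $\lim_{\ell\to\infty}\limsup_{L\to\infty}L^{-d}\|k_\ell*(m_L-m_L^0)\|_{L^1(\R)}=0$.
\end{lemma}

\begin{proof}
We repeatedly use $\|k_\ell*(\delta_a-\delta_b)\|_1\le2|a-b|/\ell$. Write $\tau_y=\tau(0,y)$.

\medskip\noindent\textbf{Step 1} (Removing the weights).
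Let $B=\{0,\dots,bW-1\}^d$. In $m_L$, we may average $x$ over $B$ instead of $[0]$. For $y\in B+n$ with $n\in bW\Z^d$, replace $\tau(x,y)$ by $\tau_n$ and $g((y-x)/L)$ by $g(n/L)$. By \eqref{eq:lip}, this changes $k_\ell*m_L$ by $O(b/\ell+b/L)L^d$ in $L^1$.

The weights now enter only through their averages over $B$ and $B+n$. These averages are bounded and tend to $\rho$ in $L^1$ as $b\to\infty$, by the mean ergodic theorem. Replace them by $\rho$, and then replace $n$ by $y$ again. Letting $L$, $\ell$ and $b$ tend to infinity in this order, we see that it suffices to prove the lemma with
\[
m_L':=\rho^2\sum_yg(y/L)\,\E\delta_{\tau_y}
\]
in place of $m_L$.

\medskip\noindent\textbf{Step 2} (Saturation along rays).
Fix $\e>0$. A small neighborhood of the origin carries an arbitrarily small multiple of $L^d$ of the mass. By a partition of unity, we may therefore assume that $g$ is supported away from the origin in a narrow cone, provided that our final error is $C\e\sum_yg(y/L)+o(L^d)$ with $C$ independent of $g$.

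Choose $v\in W\Z^d$, and put $a=\gamma(v)$, so that $|v/a-y/\gamma(y)|\le\e$ on the support of $g$. Take $v$ long enough that $a\ge1/\e$ and, by \eqref{eq:sub} and \eqref{eq:shape},
\[
\E(\Delta_y)_+\le\e a\quad\text{for all }y,\qquad\text{where }\Delta_y:=\tau_{y+v}-\tau_y-a .
\]
Since $\gamma(y+ay/\gamma(y))=\gamma(y)+a$, the quantity $\Delta_y^0:=\gamma(y+v)-\gamma(y)-a$ is $O(\e a)$ whenever $g(y/L)\ne0$.

Put $b_y=g(y/L)-g((y-v)/L)$. This is $O(1/L)$ and is supported in $|y|\le CL$, so \eqref{eq:shape} gives
\begin{equation}\label{eq:parts}
\sum_y|b_y|\,\E|\tau_y-\gamma(y)|=o(L^d).
\end{equation}
Summation by parts and \eqref{eq:parts} show that $\sum_yg(y/L)\E(\Delta_y-\Delta_y^0)=o(L^d)$. Using $|\Delta|=2\Delta_+-\Delta$, we obtain
\begin{equation}\label{eq:sat}
\sum_yg(y/L)\big(\E|\Delta_y|+|\Delta_y^0|\big)\le C\e a\sum_yg(y/L)+o(L^d).
\end{equation}

\medskip\noindent\textbf{Step 3} (Telescoping).
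The function $a\,k_a*\delta_{\tau_y}=\one_{[\tau_y,\tau_y+a)}$ differs from $\one_{[\tau_y,\infty)}-\one_{[\tau_{y+v},\infty)}$ by $|\Delta_y|$ in $L^1$. Multiplying the latter function by $g(y/L)$ and summing gives $\sum_yb_y\one_{[\tau_y,\infty)}$. The same computation applies with $\gamma(y)$ in place of $\tau_y$.

By \eqref{eq:parts}, the two telescoped sums differ by $o(L^d)$ in expected $L^1$ norm. Replacing the deterministic sum by an integral costs $(C/a)\sum_yg(y/L)+o(L^d)$ after convolution with $k_a$. Thus \eqref{eq:sat} yields
\[
\|k_a*(m_L'-m_L^0)\|_1\le C\e\sum_yg(y/L)+o(L^d).
\]
Since $\|k_\ell-k_\ell*k_a\|_1\le2a/\ell$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alld}}

Take $g(y)=y_1^2$ on a large ball, with a Lipschitz cutoff outside it. By \eqref{eq:far},
\[
\mathcal S_{y_1^2}(s)=L^2(\Phi*m_L)(s)+o(1),\qquad s\in[L,3L].
\]
On $[0,4L]$, the measure $L^2m_L^0$ has density $(d+2)\rho^2s^{d+1}\int_{\mathcal B}v_1^2\dd v$. Since $\Phi$ has integral $1/6$ and exponential tails,
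\[
\frac\pi2L^2(\Phi*m_L^0)(s)=(\mathfrak m+o(1))\,s^{d+1},\qquad s\in[L,3L].
\]
Also, $\int_L^{3L}\mathcal S_1\le CL^d$ by \eqref{eq:far}. Lemmas \ref{lem:reduce} and \ref{lem:equi} now give \eqref{eq:band} with the outer average taken over $[L,2L]$. Summing over dyadic intervals proves \eqref{eq:band}. As $\cR\ge0$, the convergence of $T^{-1}\int_{T_0}^T\cR$ follows.

The upper bound in \eqref{eq:twosided} is then Markov's inequality. For the lower bound, use \eqref{eq:band} to choose $\ell$ so that $\ell^{-1}\int_s^{s+\ell}\cR\ge\mathfrak m/2$ outside a set of $s$ of upper density at most $\e/2$. The function $\nu\bar\sigma(\nu)$ is nondecreasing, so $\cR(s)\ge e^{-3\ell}\cR(s')$ for $s'\in[s,s+\ell]$. Hence $\cR(s)\ge e^{-3\ell}\mathfrak m/2$ outside that set. \qed

\subsection{Proof of Theorem \ref{thm:rep}}

By Lemma \ref{lem:decor} below, the terms of $\mathcal C(\nu)$ with $|y-x|>2C_1T$ sum to $O(\nu^3)$ if $C_1$ is large. Every other term is $O(\nu^2)$ by \eqref{eq:minami} and the Wegner estimate. Fix $\e>0$. We may discard the sites with $|y-x|\le\sqrt T$ or $|\gamma(y-x)-T|\le\e T$, at a cost of $O(\e\nu^2T^d)$.

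Lemma \ref{lem:dos} gives $\E P_J(x,x)=2\nu(\rho_x+o(1))$. Translations are mixing, so $\E w_xw_y-\rho_x\rho_y\to0$ as $|x-y|\to\infty$. By \eqref{eq:shape}, $\Psi(T-\tau(x,y))$ tends in probability to $4$ when $\gamma(y-x)>(1+\e)T$, and to $0$ when $\gamma(y-x)<(1-\e)T$. The convergence is uniform over the remaining sites. Thus \eqref{eq:twoN} shows that each remaining term equals
\[
-4\nu^2\rho_x\rho_y\,\one(\gamma(y-x)<T)+o(\nu^2).
\]
Summing over $y$, averaging over $x$, and letting $\e\to0$ proves the theorem. \qed

\section{Analysis in one dimension}\label{sec:1d}

Let $H$ be a chain with a core. Denote its diagonal blocks by $H_k$ and put $B_k=H_{[k+1],[k]}$. By irreducibility, $B_k\neq0$ almost surely. Fix $x\in[0]$. Eliminating the blocks from left to right gives the recursion
\begin{equation}\label{eq:riccati}
M_k=(H_k-E-\Sigma_k)^{-1},\qquad\Sigma_{k+1}=B_kM_kB_k^*,\qquad v_{k+1}=-B_kM_kv_k,\qquad v_0=\delta_x .
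\end{equation}
Here $\Sigma_0$ is the self-energy of the blocks to the left of $[0]$. It is independent of $(H_k,B_k)_{k\ge0}$. For $y$ in block $k$ or to its right,
\begin{equation}\label{eq:factor}
G(y,x)=\sum_{b\in[k]}G(y,b)\,v_k(b),
\end{equation}
and the entries $G(y,b)$ depend only on $\Sigma_k$ and $(H_j,B_j)_{j\ge k}$. These formulas hold in a finite interval. By Lemma \ref{lem:schur}, they also hold on $\Z$ once localization is known.

Almost surely $v_k\ne0$. Put $S_k=-\log\|v_k\|$, and let $\mathcal X_k$ be the pair consisting of $\Sigma_k$ and the line through $v_k$. Given the past, the law of $(\mathcal X_{k+1},S_{k+1}-S_k)$ depends only on $\mathcal X_k$.

\subsection{Regeneration and localization}

By \eqref{eq:wegner}, there is $C_0$ such that $\|\Sigma_{k+1}\|\le C_0$ with probability at least $1/2$, whatever the value of $\mathcal X_k$.

\begin{lemma}[Minorization]\label{lem:minor}
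There are $p>0$ and a random pair $(\mathcal X',S')$ with the following property. Given any $\mathcal X_k$ with $\|\Sigma_k\|\le C_0$, the law of $(\mathcal X_{k+2},S_{k+2}-S_k)$ dominates $p$ times the law of $(\mathcal X',S'+\su)$. Here $\su$ is uniform on $[0,1]$ and independent of $(\mathcal X',S')$. The constant $p$ is uniform for bounded $E$.
\end{lemma}

\begin{proof}
Normalize $v=v_k$ to have length one. By the core condition, the density of $M_k$ is bounded below on the set $\mathcal M$ of matrices with all singular values in $[1/10,10]$.

The real linear map $M\mapsto Mv$ has range $\{u:\langle v,u\rangle\in\R\}$. Each $u$ in this range with $e^{-1}\le\|u\|\le1$ is the image of $\|u\|$ times a self-adjoint unitary matrix, namely a reflection or the identity. The ball of radius $1/10$ about that matrix lies in $\mathcal M$. Hence, on the event $M_k\in\mathcal M$, the vector $u=M_kv$ has a density bounded below on this shell, uniformly in $v$. In the complex case, multiplying $u$ by an independent uniform phase gives a density bounded below on the whole shell in $\C^W$. Thus, up to an irrelevant phase, the law of $u$ on this event dominates a fixed multiple of the law of $e^{-\su}\vartheta$, where $\vartheta$ is uniform on the unit sphere and independent of $\su$.

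Next restrict to $\|B_k\|\le C$. Then $\Sigma_{k+1}$ is bounded, so the conditional law of $M_{k+1}$ dominates a fixed multiple of the uniform law on $\mathcal M$. We have minorized the law of $(u,B_k,M_{k+1},B_{k+1})$ by a fixed product measure. The claim follows from $v_{k+2}=B_{k+1}M_{k+1}B_ku$ and $\Sigma_{k+2}=B_{k+1}M_{k+1}B_{k+1}^*$.
\end{proof}

We apply the splitting construction of \cite{AN} at even times. When $\|\Sigma_k\|\le C_0$, with probability $p$ we draw the next double step from the law in Lemma \ref{lem:minor} and call it a \emph{regeneration}. Otherwise we use the residual law. When $\|\Sigma_k\|>C_0$, we use the original law. From any state, a regeneration occurs within two double steps with probability at least $p/2$.

Each regeneration starts a new \emph{cycle}. The cycles $1,2,\dots$ are independent and identically distributed, and are independent of cycle $0$, which consists of everything before the first regeneration. Let $n_j$ be the number of blocks in cycle $j$ and $\Xi_j$ the increment of $S$ over it. Then $n_j$ has an exponential tail. Moreover, for $j\ge1$,
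\begin{equation}\label{eq:uniform}
\Xi_j=\Xi_j'+\su_j,
\end{equation}
where the $\su_j$ are independent uniform variables, independent of the states, the cycle lengths and the $\Xi_j'$.

The matrices $H_k,B_k$ of each double step can be recovered by sampling them from their conditional law given its initial state, final state and increment. We include the auxiliary randomness in the cycles. The matrices in cycle $j$ are then functions of cycles $j-1$ and $j$.

\begin{lemma}\label{lem:1dloc}
Every bounded open interval is localized.
\end{lemma}

\begin{proof}
We use the fluctuation argument of Schenker \cite{Sch}. By symmetry and translation invariance, assume $x\in[0]$ and $y\in[k]\cup[k+1]$ with $k\ge0$ even. Run the splitting up to time $k$, and let $N$ be the number of regenerations. Condition on the states, the regeneration times, the increments with $\su_1,\dots,\su_N$ removed, and $(H_j,B_j)_{j\ge k}$. Denote this conditional expectation by $\E'$.

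By \eqref{eq:factor}, $|G^\Lambda(y,x)|$ is then a constant times $\exp(-\sum_{j\le N}\su_j)$. Therefore
\[
\E'|G^\Lambda(y,x)|^{1/4}=q^N\big(\E'|G^\Lambda(y,x)|^{1/2}\big)^{1/2},\qquad q:=\frac{\E e^{-\su/4}}{(\E e^{-\su/2})^{1/2}}<1 .
\]
The Schur complement formula and \eqref{eq:wegner} give $\E|G^\Lambda(y,x)|^{1/2}\le C$. Since $\E q^{2N}\le Ce^{-ck}$, the Cauchy--Schwarz inequality proves \eqref{eq:FM} with $s=1/4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1d}}

Sections \ref{sec:pre}--\ref{sec:two} now apply at every $E$. Since $f_x>0$, Lemma \ref{lem:dos} gives $\rho>0$.

\medskip\noindent\textbf{Step 1} (Length of a resonant pair).
For $y\in[k]\cup[k+1]$ with $k\ge0$ even, \eqref{eq:factor} gives
\begin{equation}\label{eq:taudec}
\tau(x,y)=S_k+\log\|g_x\|+\log\frac{\|g_y\|}{|\langle g_y,v_k/\|v_k\|\rangle|}.
\end{equation}
We have $g_x|_{[k]}=G_{[k]}v_k$, and $G_{[k]}$ and its inverse are tame. By Lemmas \ref{lem:triangle} and \ref{lem:lower}, $\tau(x,y)-S_k$ and $S_{k+2}-S_k$ therefore have exponential tails, uniformly in $k$.

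A union bound shows that the sum of the absolute increments over cycle $1$ exceeds $n^2$ with probability at most $Ce^{-cn}$. So this sum has moments of all orders. Moment bounds for sums of independent variables now give, for all $\e,D>0$ and $n\ge|y-x|$,
\begin{equation}\label{eq:ld}
\P\big(\big|\tau(x,y)-|y-x|/\xi\big|>\e n\big)\le C_{\e,D}\,n^{-D},\qquad\frac1\xi=\frac{\E\Xi_1}{W\E n_1}.
\end{equation}
The same bound holds for $S_k$, and the slope is identified by \eqref{eq:shape}. Since $\Phi(u)\le2e^{2u}\one(u<0)$, sites with $|y-x|\notin[(1-\e)\xi T,(1+\e)\xi T]$ contribute negligibly to $\mathcal S_1$ and $\mathcal S_{y_1^2}$. Thus
\begin{equation}\label{eq:S2}
\mathcal S_{y_1^2}(T)=(\xi^2+o(1))\,T^2\mathcal S_1(T)+o(1).
\end{equation}

\medskip\noindent\textbf{Step 2} (Separating the endpoints).
Put $r=\lceil\log^2T\rceil$. In $w_x$, $w_y$ and the last two terms of \eqref{eq:taudec}, replace $g_a$ by $G^{\Lambda_a}\delta_a$ for $a\in\{x,y\}$. Here $\Lambda_a$ consists of the blocks within distance $r$ of the block of $a$. The resolvent identity, \eqref{eq:FM} and \eqref{eq:G} give $\|g_a-G^{\Lambda_a}\delta_a\|\preceq e^{-cr}$.

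All denominators involved have tame inverses. Together with Lemma \ref{lem:dos}, this shows that the replacement changes each summand of $\mathcal S_1$ by $O(e^{-cr})$. Summing over $|y|\le CT$ gives a negligible error. Larger $y$ remain negligible because the last term of \eqref{eq:taudec} is nonnegative. Denote the new quantities by $\tilde w$ and $\tilde\tau$. By \eqref{eq:ld}, we may also discard the sites in the cycles $j\le2r+2$.

For $y$ in cycle $j\ge2r+3$, we can write
\[
\tilde\tau(x,y)=\alpha+(\Xi_{r+1}+\dots+\Xi_{j-r-2})+\beta_y .
\]
The pair $(\alpha,\tilde w_x)$ depends only on the cycles $0,\dots,r$. The collection $(\beta_y,\tilde w_y)$, for $y$ in cycle $j$, depends only on the cycles $j-r-1,\dots,j+r$, and its law does not depend on $j$. These two groups and the middle sum are independent. By the tail bounds in Step 1, $|\alpha|+\max_y|\beta_y|=o(T)$ in probability.

\medskip\noindent\textbf{Step 3} (Renewal).
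Blackwell's theorem \cite{Bla} states that, for a nonlattice random walk with positive finite mean step $m$, the expected number of visits to $[s,s+1]$ tends to $1/m$ as $s\to\infty$. This expected number is also bounded in $s$. By \eqref{eq:uniform}, the sum over $n\ge1$ of the laws of $\Xi_1+\dots+\Xi_n$ therefore has a bounded density $\mathfrak u$, with $\mathfrak u(s)\to1/\E\Xi_1$ as $s\to\infty$.

Summing over $j$, we obtain
\[
\sum_{y>x}\E\big[w_xw_y\Phi(T-\tau(x,y))\big]
=\E\bigg[\tilde w_x\sum_{y\text{ in cycle }2r+3}\tilde w_y\int\Phi(s)\,\mathfrak u(T-\alpha-\beta_y-s)\dd s\bigg]+o(1).
\]
Comparing the laws of large numbers over sites and over cycles shows that the expected sum of $\tilde w_y$ over this cycle is $(\rho+o(1))W\E n_1$. By independence and dominated convergence, the right side tends to
\[
\rho_x\cdot\frac{\rho\,W\E n_1}{6\,\E\Xi_1}=\frac{\rho_x\rho\,\xi}6 .
\]
After averaging over $x$, the sites $y<x$ give the same contribution, by symmetry of the summand and block translation invariance. Hence $\mathcal S_1(T)\to\rho^2\xi/3$. Inserting this limit and \eqref{eq:S2} into Lemma \ref{lem:reduce} gives $\nu^{-2}\bar\sigma(\nu)=(\frac\pi6\rho^2\xi^3+o(1))T^2$. \qed

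\appendix

\section{Proof of an auxiliary lemma}

\begin{lemma}\label{lem:decor}
Uniformly over intervals $J\subset I$, we have $|\E N_{xy}-\E P_J(x,x)\,\E P_J(y,y)|\le Ce^{-c|x-y|}$.
\end{lemma}

\begin{proof}
By \eqref{eq:Q}, it suffices to bound the covariance of $P_J(x,x)$ and $P_J(y,y)$ for $n=|x-y|>3R_0$. Let $H'$ be obtained from $H$ by independently resampling the entries with both indices farther than $n/3$ from $x$.

Let $\varphi$ be $\eta^{-1}$-Lipschitz, with $0\le\varphi\le\one_J$ and $\varphi=1$ at the points of $J$ at distance at least $\eta$ from its endpoints. The spectral theorem gives $\|(\varphi(E_j)-\varphi(H'))\psi_j\|\le\eta^{-1}\|(H-H')\psi_j\|$. Consequently,
\[
\|(\varphi(H)-\varphi(H'))\varphi(H)\delta_x\|\le\eta^{-1}\sum_{|z-x|>n/3}Q(x,z)\,\|(H-H')\delta_z\| .
\]
By \eqref{eq:Q} and the Cauchy--Schwarz inequality, the right side has expectation at most $C\eta^{-1}e^{-cn}$. The same bound holds with $H$ and $H'$ exchanged. Thus $\|\varphi(H)\delta_x\|^2$ and $\|\varphi(H')\delta_x\|^2$ are both within $C\eta^{-1}e^{-cn}$, in $L^1$, of $\operatorname{Re}\langle\varphi(H')\delta_x,\varphi(H)\delta_x\rangle$.

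The Wegner estimate now gives
\[
\E|P_J(x,x)-P_J'(x,x)|\le C\eta+C\eta^{-1}e^{-cn}.
\]
Take $\eta=e^{-cn/2}$. Then $P_J(x,x)$ is exponentially close in $L^1$ to its conditional expectation given the entries that were not resampled. The same holds at $y$, and the two conditional expectations are bounded and independent.
\end{proof}

\end{document}
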